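\documentclass[preprint,12pt]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Cg}{C_{\mathrm g}}
\newcommand{\cF}{c_{\mathrm F}}
\DeclareMathOperator{\disp}{disp}
\allowdisplaybreaks

\begin{document}
\begin{frontmatter}
\title{The golden ratio and the empty boxes of arbitrary point sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can a point set that is not a lattice leave fewer boxes empty than the Fibonacci lattice does? Chaudhary and Khandelwal proved that the lattice $\{(i,ir)\}\subset(\Z/p\Z)^2$ has at least $\Cg p^3\log(p/2)+p^3/8+p^2/4$ empty periodic boxes, where $\Cg=\tau^2/(10\log\tau)$ and $\tau$ is the golden ratio. We prove this inequality for the graph of every permutation of $\Z/p\Z$, and show that the minimum over permutations is $\Cg p^3\log p+O(p^3)$ for all $p$. For lattices we find the sharp second and third terms and identify the minimizers at every Fibonacci modulus, which settles two of their open problems. We also show that the Fibonacci lattices are asymptotically optimal among all $N$-point subsets of the torus for each box area separately, when the aspect ratio is averaged logarithmically. As a consequence, the minimal dispersion of $N$ points in the unit square is $(1+2/\sqrt5+o(1))/N$. This raises the lower bound $1.504\ldots$ of Bukh and Chao to the conjectured value $1.894\ldots$. The proofs are elementary and use no computer.
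\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

Visit the points of the circle $\Z/p\Z$, $p\ge2$, in the cyclic order given by a permutation $\pi$. Any $h$ successive points $\pi(s),\dots,\pi(s+h-1)$ divide the circle into arcs, of lengths $g_1,\dots,g_h$. Which order keeps these arcs most even, for all $s$ and $h$ at once? Put
\[
\Phi(\pi)=\frac1p\sum_{s\in\Z/p\Z}\ \sum_{h=1}^{p}\ \sum_{i=1}^h\binom{g_i}2 .
\]
An arc of length $g$ contains $\binom g2$ intervals of unvisited residues, so $p\,\Phi(\pi)$ is the number of periodic boxes that miss the graph of $\pi$. For $\pi(i)=ri$ with $r$ a unit, this is the functional $\Phi(p,r)$ of Chaudhary and Khandelwal \cite{CK}.

Let $\tau=(1+\sqrt5)/2$ and $\Cg=\tau^2/(10\log\tau)=0.54405\ldots$, and let $F_n$ be the Fibonacci numbers, with $F_0=0$ and $F_1=1$. The main theorem of \cite{CK} is the inequality \eqref{eq:A} below for the permutations $i\mapsto ri$, together with the fact that $\Cg$ is attained along the Fibonacci numbers. The linearity of $\pi$ turns out to be unnecessary.

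\begin{maintheorem}[Section~\ref{sec:perm}]\label{thm:A}
For $p\ge2$ and every permutation $\pi$ of $\Z/p\Z$,
\begin{equation}\label{eq:A}
\Phi(\pi)\ge\Cg\,p^2\log\frac p2+\frac{p^2}8+\frac p4 .
\end{equation}
Moreover $\min_\pi\Phi(\pi)=\Cg p^2\log p+O(p^2)$ for all $p\ge2$.
\end{maintheorem}

So the normalized minimum over permutations converges, whereas the normalized minimum over units does not \cite[Thm.~B]{CK}.

\paragraph{Lattices} The coefficient of $p^2$ in \eqref{eq:A} is $\frac18-\Cg\log2=-0.2521\ldots$. For lattices we replace it by the best possible one. Put
\[
\cF=\frac{\Cg}2\log5-\frac3{10}-\frac{17\sqrt5}{100}=-0.24232\ldots,\qquad
M(p)=\Cg p^2\log p+\cF p^2+\frac p4 .
\]
Call $(p,r)$ a \emph{Fibonacci pair} if $p=F_n$ and $r\equiv\pm F_{n-1}\pmod p$ for some $n\ge3$.

\begin{maintheorem}[Section~\ref{sec:lattice}]\label{thm:B}
Let $r$ be a unit modulo $p\ge2$. If $(p,r)$ is a Fibonacci pair, then $|\Phi(p,r)-M(p)|\le\frac1{10}\log p$. Otherwise
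\[
\Phi(p,r)>M(p)+\frac{p^2}{400}.
\]
For every $n\ge3$, the units that minimize $\Phi(F_n,r)$ are exactly $r\equiv\pm F_{n-1}$.
\end{maintheorem}

Thus $\Phi(p,r)\ge M(p)-\frac1{10}\log p$ always, and all three terms of $M$ are sharp. This answers the question on Fibonacci minimizers in \cite[Problem~3]{CK}, checked there for $n\le28$, and the question on the second-order term in \cite[Problem~5]{CK}. The constant $\cF$ appears as a series in \cite[Remark~6.6]{CK}.

\paragraph{Boxes of a given area} The functional $\Phi$ adds up boxes of all areas, but the optimality of the golden ratio does not depend on this summation. For a set $P$ of $N$ points of the torus $\R^2/\Z^2$, let $E_P(w,z)$ be the probability that a uniformly random translate of $(0,w)\times(0,z)$ misses $P+\Z^2$. Put $t_-=1/\sqrt5$, $t_+=\tau^3/\sqrt5$, and
\[
\ell_*(y)=\min\{y-t_-,\,t_+-y\}_+,\qquad
E_*(t)=\frac1{\log\tau}\int_t^\infty(y-t)\,\ell_*(y)\,\frac{dy}{y^2},
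\]
where $x_+=\max(x,0)$.

\begin{maintheorem}[Section~\ref{sec:area}]\label{thm:C}
For every set $P$ of $N\ge1$ points of the torus, every $t>0$, and all $0<w'<w''\le1$,
\[
\int_{w'}^{w''}E_P\Bigl(w,\frac t{Nw}\Bigr)\frac{dw}w\ \ge\ E_*(t)\log\frac{w''}{w'}-24 .
\]
For the Fibonacci lattice $P=\{(i/N,\,iF_{n-1}/N)\}$ with $N=F_n$, and $[w',w'']=[1/N,1]$, the integral equals $E_*(t)\log N+O(1)$, uniformly in $t$.
\end{maintheorem}

The function $E_*$ has integral $\Cg$, and it is positive exactly for $t<t_+$. The second fact determines the planar dispersion constant. Let $\disp(N)$ be the infimum, over the $N$-point subsets of $[0,1]^2$, of the largest area of an open axis-parallel box in $[0,1]^2$ that misses the set.

\begin{maintheorem}[Section~\ref{sec:area}]\label{thm:D}
We have $N\disp(N)\ge\tau^3/\sqrt5-O(1/\log N)$. Consequently
\[
\lim_{N\to\infty}N\disp(N)=\frac{\tau^3}{\sqrt5}=1+\frac2{\sqrt5}=1.894427\ldots.
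\]
\end{maintheorem}

We do not prove that the Fibonacci lattice is the exact minimizer among all permutations of $\Z/F_n\Z$. Theorem~\ref{thm:A} places it within $(0.01+o(1))F_n^2$ of the minimum; see Section~\ref{sec:open}.

\paragraph{Method} Slide a vertical strip of width $w$ across the point set, and call two points linked if they are consecutive in height in some position of the strip. Each link survives for a range of positions whose length is a trapezoidal function of $w$. Three constraints hold at each width: the number of gaps equals the number of points in the strip, the gaps fill the circle, and at most $3N$ links occur. We attach a multiplier to each constraint and integrate against $dw/w$. What remains is an inequality for a single trapezoid, in which $\ell_*$ is the case of equality. The golden ratio enters through the number $3$: it solves $(1+\rho)/(1-\rho)=(1-\rho^2)^{-3}$ with $\rho=1/\tau$.

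\paragraph{Related work} Comparing a cost with a logarithmic length along the subtractive Euclidean algorithm is the idea of \cite{CK}. There the residual of a step can be negative, and neighboring steps compensate for it. The third constraint makes our residual nonnegative link by link, so that no continued fraction is needed. The use of links was suggested by the veering triangulations of Agol \cite{Agol}, in Gu\'eritaud's description by maximal empty rectangles \cite{Gueritaud}; the bound $3N$ is the edge count of a triangulated torus. The average over $s$ matters in Theorem~\ref{thm:A}. For initial segments alone, the sequence of de Bruijn and Erd\H os \cite{dBE} corresponds to the smaller constant $1/(4\log^22)=0.520\ldots$; compare \cite{Ramshaw}.

For dispersion, Dumitrescu and Jiang \cite{DJ} proved the lower bound $5/4$, and it follows from their work that $\lim N\disp(N)$ exists (see \cite[Sect.~1]{BC}). Bukh and Chao \cite{BC} raised the bound to $1.50476$. Kritzinger and Wiart \cite{KW} proved the upper bound $\tau^3/\sqrt5$. Lachmann and Wiart \cite{LW} showed that it is optimal among lattices, and recorded the conjecture that it is optimal in general. The other endpoint $t_-$ was already understood for arbitrary sets: a planar set with at most one point in each open box of area one has density at most $1/\sqrt5$, by Chor, Leiserson, Rivest, and Shearer \cite{CLRS}, and Boshernitzan and Delecroix \cite{BD} give a finite form of this bound.

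\paragraph{Organization} Section~\ref{sec:notation} introduces profiles, and Section~\ref{sec:links} proves the three constraints. Sections~\ref{sec:perm} to~\ref{sec:area} prove Theorems~\ref{thm:A} to~\ref{thm:D}. Section~\ref{sec:open} lists open problems, Section~\ref{sec:numbers} collects the numerical values used, and the longer calculations are in the appendices.

\section{Notation}\label{sec:notation}

\paragraph{Profiles and tents} A \emph{profile} is a function
\[
\ell(y)=\min\{y-u,\ d,\ v-y\}_+,\qquad 0<u<v<\infty,\quad 0<d\le(v-u)/2 .
\]
It is a \emph{tent} if $d=(v-u)/2$. For $m>0$ and $0<\rho<1$, $\ell_{m,\rho}$ is the tent with $u=m(1-\rho)$ and $v=m(1+\rho)$. Put $l_-=-\log(1-\rho)$ and $l_+=\log(1+\rho)$, and define functions of $\rho$ by
\begin{gather*}
L=l_-+l_+,\qquad I=l_--l_+=\sum_{k\ge1}\frac{\rho^{2k}}k,\\
J=(1+\rho)l_+-(1-\rho)l_-=\sum_{k\ge1}\frac{\rho^{2k}}{k(2k-1)} .
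\end{gather*}
Then $I+J=\rho L$, $I'=\rho L'$, $J'=L$, and $L'=2/(1-\rho^2)$. For $\ell=\ell_{m,\rho}$,
\begin{equation}\label{eq:moments}
\int\ell\,dy=m^2\rho^2,\qquad\int\ell\,\frac{dy}y=mJ,\qquad\int\ell\,\frac{dy}{y^2}=I,\qquad\log\frac vu=L .
\end{equation}
The function $\ell_*$ is the tent with $\rho=1/\tau$ and $m=m_*=\tau^2/\sqrt5$. For it,
\begin{equation}\label{eq:golden}
I=m_*J=\log\tau,\qquad L=3\log\tau .
\end{equation}

\paragraph{Residuals} Given a convex function $\psi$ on $(0,\infty)$ and a number $\mu\ge0$, the \emph{residual} of a profile is
\[
R(\ell)=\int\psi(y)\,\ell(y)\,\frac{dy}{y^2}+\mu\log\frac vu .
\]

\section{Links}\label{sec:links}

Let $P$ be a set of $N$ points of the torus with distinct first coordinates and distinct second coordinates. For $0<w\le1$, the points of $P+\Z^2$ in a strip $(x,x+w)\times\R$ have distinct heights. A \emph{link} $e$ is a pair of points of $P+\Z^2$, taken up to translation by $\Z^2$, that are consecutive in height in some such strip. There are finitely many links.

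Let $g_e$ and $u_e$ be the vertical and horizontal distances between the two points. The rectangle that they span can be extended by $\alpha$ to the left and by $\gamma$ to the right before it meets a point of intermediate height, where $\alpha,\gamma\in(0,\infty]$. Put $d_e=\min(\alpha,\gamma)$ and $v_e=u_e+\alpha+\gamma$. By periodicity, either $v_e\le1$ or $d_e=v_e=\infty$. The values of $x$ for which the two points are consecutive in $(x,x+w)\times\R$ form an interval of length
\[
\ell_e(w)=\min\{w-u_e,\ d_e,\ v_e-w\}_+ .
\]
We say that $e$ is \emph{alive} at $w$ if $u_e<w<v_e$. For $c>0$ put $\ell_e^c(y)=c\,\ell_e(y/c)$. If $0<u_e<v_e<\infty$, then $\ell_e^c$ is a profile, and the substitution $y=cw$ gives
\begin{equation}\label{eq:rescale}
\int_{u_e}^{v_e}\Bigl(\frac{\ell_e(w)}w\,\psi(cw)+\mu\Bigr)\frac{dw}w=R(\ell_e^c).
\end{equation}

\begin{lemma}[Three constraints]\label{lem:links}
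Let $0<w\le1$, and let $\varepsilon(w)$ be the measure of the set of $x\in[0,1)$ whose strip is empty. Then
\[
\sum_e\ell_e(w)=Nw,\qquad\sum_eg_e\ell_e(w)=1-\varepsilon(w),
\]
and at most $3N$ links are alive at $w$. Moreover, for $z>0$,
\[
E_P(w,z)=\varepsilon(w)+\sum_e(g_e-z)_+\,\ell_e(w).
\]
\end{lemma}

\begin{proof}
The heights of the points in a nonempty strip cut $\R/\Z$ into arcs. There are as many arcs as points, and their lengths add up to $1$. In an arc of length $g$, the lower ends of the empty intervals of length $z$ fill a set of measure $(g-z)_+$. Integrating over $x\in[0,1)$ gives the three identities.

Being alive is an open condition on $w$. For the count we may therefore assume that $w<1$ and that $w$ is not the horizontal distance between two points of $P+\Z^2$. As $x$ runs through one period, $N$ points enter the strip and $N$ points leave it, one at a time. An entry creates at most two consecutive pairs, and an exit creates at most one. Every link alive at $w$ is created at one of these events.
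\end{proof}

\begin{lemma}[Tents suffice]\label{lem:tents}
If $R\ge0$ on all tents, then $R\ge0$ on all profiles.
\end{lemma}

\begin{proof}
Suppose that some profile has negative residual. Among the profiles with the same $d$ and with support inside its support, choose one, with parameters $(u,d,v)$, that minimizes $R$. It is not a tent, so we may increase $u$ or decrease $v$. Hence
\[
\partial_uR=-\int_u^{u+d}\psi\,\frac{dy}{y^2}-\frac\mu u\ge0,\qquad
\partial_vR=\int_{v-d}^v\psi\,\frac{dy}{y^2}+\frac\mu v\le0 .
\]
So $\psi\le0$ at a point of $[u,u+d]$ and at a point of $[v-d,v]$. By convexity, $\psi\le0$ on $[u+d,v-d]$. The tent with support $[u,v]$ exceeds the profile only on that interval. Its residual is therefore negative, a contradiction.
\end{proof}

\section{The golden constant for permutations}\label{sec:perm}

In this section and the next, $\lambda=2\Cg$ and $\psi(y)=y^2-2\lambda y+a$, where $a$ and $\mu$ are determined by
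\begin{equation}\label{eq:multipliers}
a+3\mu=\lambda,\qquad a+\tau\mu=\frac{\tau^5}{5\sqrt5}.
\end{equation}
Thus $a=0.879\ldots$ and $\mu=0.0695\ldots$. By \eqref{eq:moments},
\begin{equation}\label{eq:square}
R(\ell_{m,\rho})=\Bigl(m\rho-\frac{\lambda J}\rho\Bigr)^2+\sigma(\rho),\qquad
\sigma(\rho)=aI+\mu L-\frac{\lambda^2J^2}{\rho^2}.
\end{equation}

\begin{lemma}\label{lem:sigma}
We have $\sigma(0+)=\sigma(1/\tau)=0$. For some $\rho_0\in(0,1/\tau)$, the function $\sigma$ increases on $(0,\rho_0)$, decreases on $(\rho_0,1/\tau)$, and increases on $(1/\tau,1)$. In particular, $R\ge0$ on all profiles.
\end{lemma}

\begin{proof}
Since $(J/\rho)'=I/\rho^2$,
\[
\frac{\sigma'}{L'}=\mu+a\rho-\lambda^2\rho\cdot\frac{(1-\rho^2)I}{\rho^2}\cdot\frac J{\rho^2}.
\]
At $\rho=1/\tau$ we have $\lambda I=\tau^2/5$ and $\lambda J=1/\sqrt5$ by \eqref{eq:golden}. The two equations \eqref{eq:multipliers} then say that $\sigma$ and $\sigma'$ vanish there. Also $\sigma(0+)=0$, so Rolle's theorem gives a zero $\rho_0\in(0,1/\tau)$ of $\sigma'$. Next,
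\[
\frac{(1-\rho^2)I}{\rho^2}=1-\sum_{k\ge1}\frac{\rho^{2k}}{k(k+1)},\qquad
\frac J{\rho^2}=1+\sum_{k\ge1}\frac{\rho^{2k}}{(k+1)(2k+1)} .
\]
For $k\ge1$, the coefficient of $\rho^{2k}$ in the product of these series is at most $\frac1{(k+1)(2k+1)}-\frac1{k(k+1)}<0$. Hence $\sigma'/L'$ is strictly convex. It is negative between its two zeros and positive elsewhere. The last assertion follows from \eqref{eq:square} and Lemma~\ref{lem:tents}.
\end{proof}

Apply Section~\ref{sec:links} to the graph of $\pi$, with all lengths multiplied by $p$. The numbers $g_e,u_e,d_e,v_e$ are then integers or infinite. For real $w\in[1,p]$, Lemma~\ref{lem:links} becomes
\begin{equation}\label{eq:scaled}
\sum_e\ell_e(w)=pw,\qquad\sum_eg_e\ell_e(w)=p^2,\qquad\#\{e\text{ alive at }w\}\le3p .
\end{equation}
The links are of three kinds.
\begin{itemize}
\item There are $p$ \emph{loops}, each joining a point to its vertical translate. They have $g_e=p$ and $(u_e,d_e,v_e)=(0,1,2)$.
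\item There are $2p$ \emph{terminal} links, with $g_e=1$ and $v_e=\infty$. Two points of $(\Z/p\Z)^2$ at adjacent heights give two of them, one for each way around the torus, with $u_e=bp$ and $u_e=(1-b)p$ for some $0<b<1$.
\item The other links are \emph{ordinary}. They have $1<g_e<p$ and $1\le u_e<v_e\le p$.
\end{itemize}
Define the \emph{excess}
\[
\Delta(\pi)=\frac{2\Phi(\pi)}{p^2}-\lambda\log\frac p2-\frac14-\frac1{2p},
\]
so that \eqref{eq:A} is the statement $\Delta(\pi)\ge0$.

\begin{proposition}\label{prop:excess}
For every permutation $\pi$ of $\Z/p\Z$,
\[
\Delta(\pi)\ge\frac1p\sum_{e\ \mathrm{ordinary}}R\bigl(\ell_e^{\,g_e/p}\bigr).
\]
\end{proposition}

\begin{proof}
Let $Q(w)=\sum_eg_e^2\ell_e(w)$. At an integer $h$, $Q(h)$ is the sum of the squared arcs over the $p$ windows of $h$ successive points. Hence
\[
\sum_{h=1}^pQ(h)=2p\,\Phi(\pi)+p^3,\qquad Q(1)=p^3,\qquad Q(p)=p^2 .
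\]
Since $Q$ is linear between consecutive integers, $\int_1^pQ=2p\,\Phi(\pi)+(p^3-p^2)/2$. Put
\[
R_e=\int_{[1,p]\cap(u_e,v_e)}\Bigl(\frac{\ell_e(w)}w\,\psi\Bigl(\frac{g_ew}p\Bigr)+\mu\Bigr)\frac{dw}w .
\]
By \eqref{eq:scaled} and $2\lambda-a-3\mu=\lambda$,
\begin{equation}\label{eq:total}
\frac1p\sum_eR_e\le\int_1^p\Bigl(\frac{Q(w)}{p^3}-\frac\lambda w\Bigr)dw
=\frac{2\Phi(\pi)}{p^2}+\frac12-\frac1{2p}-\lambda\log p .
\end{equation}

For an ordinary link, $R_e=R(\ell_e^{\,g_e/p})$ by \eqref{eq:rescale}. For a loop,
\[
R_e=\tfrac12-2\lambda(2\log2-1)+a(1-\log2)+\mu\log2 .
\]
For a terminal link with $u_e=bp$,
\[
R_e=T(b):=\int_b^1(y-b)\,\psi(y)\,\frac{dy}{y^2}-\mu\log b,\qquad T''(b)=\frac{\psi(b)+\mu}{b^2}.
\]
With $\zeta=1/(b(1-b))\ge4$ we get
\[
T''(b)+T''(1-b)=2-2\lambda\zeta+(a+\mu)(\zeta^2-2\zeta).
\]
This increases for $\zeta\ge4$ and equals $2-16\mu>0$ at $\zeta=4$. So $T(b)+T(1-b)$ is convex and symmetric, and it is at least
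\[
2T(\tfrac12)=\tfrac14-2\lambda(1-\log2)+a(2\log2-1)+2\mu\log2 .
\]
One loop and one pair of terminal links therefore contribute at least $\frac34-\lambda\log2$. There are $p$ of each, and \eqref{eq:total} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Lemma~\ref{lem:sigma} and Proposition~\ref{prop:excess} give \eqref{eq:A}. A permutation with $\Phi(\pi)\le\Cg p^2\log p+O(p^2)$ is constructed for every $p$ in \ref{app:upper}.
\end{proof}

\section{The second-order term and the Fibonacci minimizers}\label{sec:lattice}

Let $\pi(i)=ri$, and write $\Delta(p,r)$ for its excess. As in \cite[Sect.~6]{CK}, we run the subtractive Euclidean algorithm, starting here from $(A,B,U,V)=(p,r,0,1)$. A quadruple with $A>B$ is a \emph{step}. To pass to the next quadruple, replace $(A,U)$ by $(A-B,U+V)$, and then exchange $(A,U)$ with $(B,V)$ if $A<B$. The algorithm ends at $A=B=1$.

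Throughout, $AV+BU=p$, and $(U,A)$ and $(V,-B)$ form a basis of the lattice $\{(i,j):j\equiv\pm ri\pmod p\}$, with a sign that changes at each exchange. The sign does not affect the data of the links. The next lemma is a form of the three-distance theorem \cite{AB}.

\begin{lemma}\label{lem:steps}
Each step gives $p$ links with $g_e=A$ and $(u_e,d_e,v_e)=(U,V,U+2V)$. These are all the links that are not terminal.
\end{lemma}

\begin{proof}
Suppose that $i(U,A)+j(V,-B)$ has height strictly between $0$ and $A$. Then either $i,j\ge1$, or $i\le0$ and $j\le-1$. Its first coordinate is accordingly at least $U+V$ or at most $-V$. These values occur for $(i,j)=(1,1)$ and $(0,-1)$. So the pair $(0,0)$, $(U,A)$ is a link with $\alpha=\gamma=V$, and so are its $p$ translates.

Put $\Theta_{U,V}(w)=(w-U)_++(w-V)_+-(w-U-V)_+$. The link just found has $\ell_e=\Theta_{U,V}-\Theta_{U+V,V}$. These differences telescope, starting from $\Theta_{0,1}(w)=w$. For the final quadruple $U+V=p$, and on $[1,p]$ the function $\Theta_{U,V}$ is the sum of $\ell_e$ over a pair of terminal links. The links listed thus exhaust the first sum in \eqref{eq:scaled}.
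\end{proof}

The first step gives the loops. Call the later steps ordinary. For an ordinary step, $\ell_e^{A/p}$ is the tent with
\begin{equation}\label{eq:steptent}
\rho=\frac V{U+V},\qquad m\rho=\frac{AV}p .
\end{equation}
The first ordinary step has $\rho=1/2$ and $\{A,B\}=\{r,p-r\}$. From one step to the next, $\rho$ becomes $1/(1+\rho)$ if there is an exchange, and $\rho/(1+\rho)$ otherwise.

\begin{proposition}\label{prop:gap}
If $(p,r)$ is not a Fibonacci pair, then $\Delta(p,r)>1/40$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:excess}, $\Delta(p,r)$ is at least the sum of the nonnegative residuals \eqref{eq:square} of the ordinary steps. We use the values in Section~\ref{sec:numbers}. The first ordinary step contributes at least $\sigma(1/2)>0.00526$.

Suppose that every ordinary step has $A\le2B$. Then the last step has $(A,B)=(2,1)$, and each other ordinary step is followed by $(B,A-B)$. Reading backward shows that $(p,r)$ is a Fibonacci pair. So there is a first ordinary step with $A>2B$. The ordinary steps before it all lead to exchanges, so it has $\rho\in[1/2,2/3]$.

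The next step $(A',B',U',V')$ is reached without an exchange and has $\rho'\in[1/3,2/5]$. By Lemma~\ref{lem:sigma},
\[
\sigma(\rho')\ge\min\{\sigma(1/3),\sigma(2/5)\}>0.01187 .
\]
If $A'<2B'$, a further step follows, with $\rho''=1/(1+\rho')\ge5/7$. It contributes at least $\sigma(5/7)>0.00875$. If $A'\ge2B'$, then
\[
\frac{A'V'}p=\frac{A'V'}{A'V'+B'U'}\ge\frac{2\rho'}{1+\rho'}\ge\frac{10}7\rho' .
\]
Since $J/\rho^2$ increases, its value at $2/5$ gives $\lambda J(\rho')/\rho'<1.12\,\rho'$. So the square in \eqref{eq:square} for this step exceeds $(0.3\rho')^2\ge0.01$. In both cases
\[
\Delta(p,r)>0.00526+0.01187+0.00875>1/40.\qedhere
\]
\end{proof}

For a Fibonacci pair, the steps have
\begin{equation}\label{eq:fibsteps}
(A,U,V)=(F_{n-k},F_k,F_{k+1}),\qquad0\le k\le n-3,
\end{equation}
and $\Phi$ can be summed exactly. Put $\Delta_{\mathrm F}=2\cF+\lambda\log2-\frac14=0.019565\ldots$, so that
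\begin{equation}\label{eq:DeltaM}
\Phi(p,r)-M(p)=\tfrac12p^2\bigl(\Delta(p,r)-\Delta_{\mathrm F}\bigr).
\end{equation}

\begin{lemma}\label{lem:fib}
For $n\ge6$, $|\Delta(F_n,F_{n-1})-\Delta_{\mathrm F}|\le\frac n4\tau^{-2n}$.
\end{lemma}

The proof is in \ref{app:fib}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For a pair that is not Fibonacci, use Proposition~\ref{prop:gap}, \eqref{eq:DeltaM}, and $\frac1{40}-\Delta_{\mathrm F}>\frac1{200}$.

For a Fibonacci pair with $n\ge6$, Lemma~\ref{lem:fib} and Binet's formula give
\[
|\Phi(p,r)-M(p)|\le\frac n{39}\le\frac{(n-2)\log\tau}{10}\le\frac{\log p}{10}.
\]
They also give $\Delta(p,r)\le\Delta_{\mathrm F}+\frac32\tau^{-12}<\frac1{40}$. By Proposition~\ref{prop:gap}, the units $\pm F_{n-1}$ are then the only minimizers.

For $p=2,3,5$ the Fibonacci pairs have $\Phi=1,4,17$. The differences $\Phi-M(p)$ are $-0.039\ldots$, $0.051\ldots$, and $-0.082\ldots$, all within the stated bound. The only other units for these moduli are $r\equiv\pm1\pmod5$, with $\Phi=20$.
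\end{proof}

\section{Boxes of a given area}\label{sec:area}

We now replace the square in $\psi$ by $(y-t)_+$. Put
\[
\kappa=\kappa(t)=-E_*'(t)=\frac1{\log\tau}\int_t^\infty\ell_*(y)\,\frac{dy}y .
\]
By \eqref{eq:golden}, $0\le\kappa\le1$, and $E_*(t)=1-t$ for $t\le t_-$.

\begin{lemma}\label{lem:hinge}
Let $t_-<t<t_+$. There are numbers $c$ and $\mu>0$ such that, with $\psi(y)=(y-t)_+-\kappa y+c$:
\begin{enumerate}
\item[(i)] $R\ge0$ on all profiles;
\item[(ii)] $\kappa-c-3\mu=E_*(t)$;
\item[(iii)] $c+\mu\ge0$, and $\psi(y)\ge0$ for $y\ge4$.
\end{enumerate}
\end{lemma}

The proof is in \ref{app:hinge}. It gives an error term that becomes small as $t$ approaches $t_+$.

\begin{proposition}\label{prop:area}
Under the hypotheses of Theorem~\ref{thm:C},
\[
\int_{w'}^{w''}E_P\Bigl(w,\frac t{Nw}\Bigr)\frac{dw}w\ge E_*(t)\log\frac{w''}{w'}-24\,\kappa(t).
\]
Repeated points are allowed in $P$.
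\end{proposition}

\begin{proof}
For $t\le t_-$ use the union bound $E_P(w,z)\ge1-Nwz$. For $t\ge t_+$ the right side is zero. So let $t_-<t<t_+$. The function $E_P$ depends continuously on the points, and we may assume that their coordinates are distinct.

Put $z=t/(Nw)$. By Lemma~\ref{lem:links} and $\kappa\le1$,
\begin{align*}
\frac1N\sum_e\frac{\ell_e(w)}w\,\psi(Ng_ew)&=E_P(w,z)-\varepsilon(w)-\kappa\bigl(1-\varepsilon(w)\bigr)+c\\
&\le E_P(w,z)-\kappa+c .
\end{align*}
At most $3N$ links are alive, so Lemma~\ref{lem:hinge}(ii) gives
\[
E_P(w,z)-E_*(t)\ge\frac1N\sum_{e\text{ alive at }w}\Bigl(\frac{\ell_e(w)}w\,\psi(Ng_ew)+\mu\Bigr).
\]

Integrate over $[w',w'']$ against $dw/w$. A link with $[u_e,v_e]\subset[w',w'']$ contributes a nonnegative amount, by \eqref{eq:rescale} and Lemma~\ref{lem:hinge}(i). Any other link that contributes is alive at $w'$ or at $w''$, so there are at most $6N$ of them. For such a link put $y=Ng_ew$. Since $0\le\ell_e(w)/w\le1$, Lemma~\ref{lem:hinge}(iii) shows that the term in parentheses is at least $-\kappa y$, and that it is nonnegative for $y\ge4$. Its integral is therefore at least $-4\kappa$.
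\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The inequality follows from Proposition~\ref{prop:area}. For the Fibonacci lattice, $\varepsilon(w)=0$ when $w\ge1/N$. By Lemmas~\ref{lem:links} and~\ref{lem:steps} and \eqref{eq:fibsteps}, the integral equals
\[
\sum_{k=1}^{n-3}\int(y-t)_+\,\ell^{(k)}(y)\,\frac{dy}{y^2}+O(1).
\]
The term $O(1)$ comes from the loops and the terminal links. Here $\ell^{(k)}$ is the tent with endpoints $F_kF_{n-k}/F_n$ and $F_{k+3}F_{n-k}/F_n$. These are bounded away from $0$, and they differ from $t_-$ and $t_+$ by $O(\tau^{-2k}+\tau^{-2(n-k)})$. So the $k$th term is $E_*(t)\log\tau$ up to an error of the same order, uniformly in $t$. Finally $n\log\tau=\log N+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $N$ be large, and put $\delta=600/\log N$ and $t=t_+-\delta$. On $[t,t_+]\subset[1,2]$ we have $\ell_*(y)=t_+-y$. Hence
\[
\kappa(t)\le\frac{\delta^2}{2\log\tau},\qquad E_*(t)\ge\frac{\delta^3}{24\log\tau}.
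\]
Suppose that an $N$-point set in $[0,1]^2$ meets every open box of area $t/N$ in the square, and project it to the torus. An empty $w\times z$ box with $wz=t/N$ must cross a side of the square, so $E_P(w,z)\le w+z$. This is at most $3N^{-1/4}$ for $N^{-3/4}\le w\le N^{-1/4}$. Proposition~\ref{prop:area} on this range gives
\[
\frac{\delta^3}{24}-3N^{-1/4}\log\tau\le\frac{24\,\delta^2}{\log N}=\frac{\delta^3}{25},
\]
which is false for large $N$. Hence $N\disp(N)\ge t_+-\delta$.

The limit of $N\disp(N)$ exists \cite[Sect.~1]{BC}, and Kritzinger and Wiart \cite{KW} proved that $\liminf N\disp(N)\le\tau^3/\sqrt5$.
\end{proof}

\begin{remark}
By \eqref{eq:moments}, $\int_0^\infty E_*(t)\,dt=\frac1{2\log\tau}\int\ell_*\,dy=\Cg$. Integrating Theorem~\ref{thm:C} over $0<t<2$, with $[w',w'']=[2/N,1]$, gives
\[
N\int_0^1\!\!\int_0^1E_P(w,z)\,dw\,dz\ge\Cg\log\frac N2-48
\]
for every set of $N\ge3$ points of the torus. So the constant $\Cg$ does not depend on the points lying on a grid.
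\end{remark}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item \emph{Exact optimality.} Does the Fibonacci lattice minimize $\Phi$ among all permutations of $\Z/F_n\Z$? Theorems~\ref{thm:A} and~\ref{thm:B} give
\[
\tfrac18-\Cg\log2\le\liminf_{p\to\infty}\Bigl(\frac{\min_\pi\Phi(\pi)}{p^2}-\Cg\log p\Bigr)\le\cF ,
\]
and we expect equality on the right. The proof of Proposition~\ref{prop:gap} does not extend as it stands, because a permutation can differ from the Fibonacci lattice in a small proportion of its links.
\item \emph{The rate in the dispersion problem.} Can the error $O(1/\log N)$ in Theorem~\ref{thm:D} be replaced by a negative power of $N$?
\item \emph{Typical moduli.} The behavior of $\min_r\Phi(p,r)$ for typical $p$ and along the primes \cite[Problems~1 and~2]{CK} is not addressed here.
\end{enumerate}

\section{Numerical values}\label{sec:numbers}

The proofs use only the evaluation of a few explicit constants. We have
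\[
\lambda=1.088100\ldots,\qquad a=0.879342\ldots,\qquad\mu=0.069585\ldots.
\]
The entries below follow from $J/\rho=L-I/\rho$ and \eqref{eq:square}, and are truncated after the last digit shown.
\begin{center}
\begin{tabular}{@{}ccccc@{}}
\toprule
$\rho$ & $I$ & $L$ & $\lambda J/\rho$ & $\sigma(\rho)$\\
\midrule
$1/3$ & $\log(9/8)$ & $\log2$ & $0.36973$ & $0.01510$\\
$2/5$ & $\log(25/21)$ & $\log(7/3)$ & $0.44766$ & $0.01187$\\
$1/2$ & $\log(4/3)$ & $\log3$ & $0.56934$ & $0.00526$\\
$5/7$ & $\log(49/24)$ & $\log6$ & $0.86230$ & $0.00875$\\
\bottomrule
\end{tabular}
\end{center}

\appendix
\section{Proofs for Sections~\ref{sec:perm} and~\ref{sec:lattice}}

\subsection{Proof of Lemma~\ref{lem:fib}}\label{app:fib}

A link from the step $(A,B,U,V)$ has $\sum_h\ell_e(h)=V^2$. So by Lemma~\ref{lem:steps} and \eqref{eq:fibsteps}, with $\nu=n+1$ and $i,j\ge0$,
\[
\Phi(F_n,F_{n-1})=\sum_{i+j=\nu}F_i^2\binom{F_j}2 .
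\]
Binet's formula turns the two sums involved into geometric series:
\begin{align*}
25\sum_{i+j=\nu}F_i^2F_j^2&=\nu\bigl(\tau^{2\nu}+\tau^{-2\nu}+4(-1)^\nu\bigr)+F_{2\nu},\\
2\sum_{i+j=\nu}F_i^2F_j&=F_\nu F_{\nu+1}-F_{\nu-1}+(-1)^\nu .
\end{align*}
Put $\eta=(-1)^n\tau^{-2n}$, so that $p=F_n=\tau^n(1-\eta)/\sqrt5$. Then
\[
(1-\eta)^2\,\frac{2\Phi-p/2}{p^2}=\frac\nu5\bigl(\tau^2-4\eta+\tau^{-2}\eta^2\bigr)+b_0+2\eta+b_2\eta^2,
\]
where
\[
b_0=\frac{\tau^2}{5\sqrt5}-\frac{\tau^3}2=-1.88386\ldots,\qquad
b_2=\frac{\tau^{-3}}2-\frac{\tau^{-2}}{5\sqrt5}=0.08386\ldots.
\]
We have $\lambda\log p=n\tau^2/5-\Cg\log5+\lambda\log(1-\eta)$ and $2\cF=\Cg\log5+\tau^2/5+b_0$. Therefore
\begin{align*}
\frac{\Delta(F_n,F_{n-1})-\Delta_{\mathrm F}}\eta
&=\nu\cdot\frac{2\tau^2-4-\sqrt5\,\eta}{5(1-\eta)^2}\\
&\quad+\Bigl(\frac{2+2b_0+(b_2-b_0)\eta}{(1-\eta)^2}-\frac{\lambda\log(1-\eta)}\eta\Bigr).
\end{align*}
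For $n\ge6$ we have $|\eta|<0.0032$. The factor multiplying $\nu$ then lies in $(0.24,0.25)$, and the term in large parentheses lies in $(-0.75,-0.6)$. So the quotient lies in $(0,n/4)$. \qed

\subsection{The upper bound in Theorem~\ref{thm:A}}\label{app:upper}

Let $N=F_n$ be the least Fibonacci number with $N\ge p$, so that $N<2p$. For $0\le i<p$ let $x_i\in[0,N)$ be the residue of $iF_{n-1}$. Let $\pi(i)$ be the number of $x_j$ smaller than $x_i$.

Consider the lattice $\{(i,j):j\equiv iF_{n-1}\pmod N\}$. Its nonzero vectors on the axes have length at least $N$. Its other vectors have $|ij|\ge N/3$, because $F_{n-1}/N$ has an expansion with all partial quotients equal to $1$. For $1\le g\le N$, rescale the axes so that a $p\times g$ box becomes a square and the lattice has covolume one. All nonzero vectors then have length at least $\sqrt{2/3}$, so the box contains $pg/N+O(\sqrt g)$ lattice points. Hence an arc of length $g$ between two of the $x_i$ corresponds to an arc of length $pg/N+O(\sqrt g)$ for $\pi$.

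By \eqref{eq:fibsteps}, the arcs $g_1,\dots,g_h$ cut out by $h$ successive multiples of $F_{n-1}$ modulo $N$ have length $O(p/h)$. For a window with $0\le s\le p-h$, the squared arcs of $\pi$ therefore add up to
\[
(p/N)^2\sum_ig_i^2+O(p^{3/2}h^{-1/2}).
\]
There are fewer than $h$ other windows. Each contains a window of the first kind with at least $h/2$ points, so its squared arcs add up to $O(p^2/h)$. Averaging over $s$ and summing over $h\le p$ gives
\[
\Phi(\pi)\le(p/N)^2\,\Phi(N,F_{n-1})+O(p^2).
\]
By Lemma~\ref{lem:fib}, this is $\Cg p^2\log p+O(p^2)$. \qed

\section{Proof of Lemma~\ref{lem:hinge}}\label{app:hinge}

Put $f(y)=(y-t)_+-\kappa y$. Since $0<\kappa<1$, $f$ decreases on $(0,t]$ and increases on $[t,\infty)$.

\emph{The best scale.} For fixed $\rho$, the integral $\int f\,\ell_{m,\rho}\,dy/y^2$ equals $\int f(mx)\,\ell_{1,\rho}(x)\,dx/x^2$, which is convex in $m$. Its derivative vanishes exactly when
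\begin{equation}\label{eq:scale}
\int_{t/m}^\infty\ell_{1,\rho}(x)\,\frac{dx}x=\kappa J .
\end{equation}
This equation has a unique solution $m=m(\rho)$. The corresponding tent has $u<t<v$, and $m(\rho)$ is continuously differentiable by the implicit function theorem. The definition of $\kappa$ gives $m(1/\tau)=m_*$. From now on $m=m(\rho)$, and $G(\rho)$ is the minimal value of the integral.

The partial derivatives of the integral with respect to $u$ and $v$ are $-\int_u^mf\,dy/y^2$ and $\int_m^vf\,dy/y^2$. Also $u\int_u^mdy/y^2=v\int_m^vdy/y^2=\rho$. Stationarity under scaling therefore says that $f$ has the same mean $\theta=\theta(\rho)$ on both halves of the tent, with respect to $dy/y^2$:
\begin{equation}\label{eq:means}
\int_u^m(f-\theta)\frac{dy}{y^2}=\int_m^v(f-\theta)\frac{dy}{y^2}=0 .
\end{equation}
It follows that $G'=\rho\theta\,(v'/v-u'/u)=\theta I'$. Put
\[
W=\theta I-G=\int(\theta-f)\,\ell_{m,\rho}\,\frac{dy}{y^2},
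\]
so that $W'=\theta'I$ and $W(0+)=0$. On at least one of the two halves, $f$ increases strictly away from $m$. Hence $q:=\theta-f(m)>0$. We claim that
\begin{equation}\label{eq:key}
\rho\,\theta'J>\max\{W,0\}\qquad(0<\rho<1).
\end{equation}

\emph{The claim implies the lemma.} By \eqref{eq:key}, $\theta'>0$, and so $W>0$. For any constant $c$, the identity $I+J=\rho L$ gives
\[
\Bigl(\frac{G+cI}L\Bigr)'=\frac{L'J}{L^2}\Bigl(c+\theta+\frac WJ\Bigr),\qquad
\Bigl(\theta+\frac WJ\Bigr)'=\frac L{J^2}\,(\rho\,\theta'J-W)>0 .
\]
Take $c=-\theta-W/J$ and $\mu=\rho W/J>0$, both evaluated at $\rho=1/\tau$. Then $(G+cI)/L$ is smallest at $1/\tau$, where it equals $\rho(\theta+c)=-\mu$. So every tent with parameter $\rho$ has residual at least $G+cI+\mu L\ge0$, and $R(\ell_*)=0$. Lemma~\ref{lem:tents} gives (i). By \eqref{eq:golden}, the equation $R(\ell_*)=0$ is (ii).

For tents with $v=t$ and $u\to0$ we have $R=(c+\mu)\log(1/u)+O(1)$. Hence $c+\mu\ge0$. At $\rho=1/\tau$, convexity and $\theta>f(m)$ give $\theta\le f(t_+)$. Also $W\le(\theta-f(t))I$ and $I/J=m_*<1.2$. Therefore
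\[
-\psi(t)=\theta-f(t)+W/J\le2.2\,(1-\kappa)(t_+-t).
\]
So $\psi(y)\ge0$ for $y\ge t+2.2\,(t_+-t)$, and this threshold is less than $4$. This proves (iii).

\emph{A formula for $\theta'$.} It remains to prove \eqref{eq:key} at a given $\rho$. Rescaling $y$ and $t$ together, with $\kappa$ fixed, multiplies both sides by the same factor. So we may assume that $m=1$, $u=1-\rho$, and $v=1+\rho$ at this $\rho$. Put $X=\rho\theta'$ and
\[
K_-=\frac{f(u)-f(1)-\rho q}u,\qquad K_+=\frac{f(v)-f(1)+\rho q}v .
\]
Differentiating \eqref{eq:means}, with $u'=um'-1$ and $v'=vm'+1$, gives
\[
X+q=K_-(1-um')=K_+(1+vm').
\]
The means of $y$ on the two halves, with respect to $dy/y^2$, are $y_-=ul_-/\rho$ and $y_+=vl_+/\rho$. Since $f$ lies below its chords,
\[
\rho q\le\bigl(f(u)-f(1)\bigr)(1-y_-),\qquad\rho q\le\bigl(f(v)-f(1)\bigr)(y_+-1).
\]
Thus $K_-\ge ql_-/(1-y_-)>0$ and $K_+\ge ql_+/(y_+-1)>0$. Eliminating $m'$, we obtain
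\begin{equation}\label{eq:harmonic}
\frac2{X+q}=\frac v{K_-}+\frac u{K_+}\le\frac1q\Bigl(\frac v{l_-}-\frac u{l_+}\Bigr)=\frac J{q\,l_-l_+}.
\end{equation}
The inequality between the logarithmic and arithmetic means gives $\rho/l_\pm<1\pm\rho/2$. Hence
\begin{equation}\label{eq:logmean}
2l_-l_+>\rho L=I+J .
\end{equation}
By \eqref{eq:harmonic} and \eqref{eq:logmean}, $XJ>qI>0$.

\emph{The case $t\ge1$.} Here $f(y)\ge f(1)-\kappa(y-1)$ for all $y$. Since $J\le I$, \eqref{eq:moments} gives $W\le qI+\kappa(J-I)\le qI<XJ$.

\emph{The case $t<1$.} Put $s=1-\kappa$, so that $f(y)=sy+(t-y)_+-t$. As $f$ is linear on $[t,v]$,
\[
q=s(y_+-1),\qquad K_+=sl_+,\qquad K_-=\frac{t-u-svl_+}u,
\]
and
\begin{equation}\label{eq:Wleft}
W\le\bigl(\theta-f(t)\bigr)I=\bigl(q+s(1-t)\bigr)I .
\end{equation}
Equation \eqref{eq:scale} reads $sJ=t-u-u\log(t/u)$. Substituting in the equality of \eqref{eq:harmonic} gives
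\[
(X+q)J=\frac{2sl_+}u\bigl(J-vl_+\,\xi(t)\bigr),\qquad
\xi(t)=1-\frac{u\log(t/u)}{t-u}=1-\int_0^1\frac{u\,dx}{u+x(t-u)} .
\]
The function $\xi$ is concave, with $\xi(1)=1-y_-$ and $\xi'(1)=u(l_--\rho)/\rho^2$. Also $J-vl_+(1-y_-)=ul_-(y_+-1)$. Bounding $\xi$ by its tangent at $1$ therefore yields
\[
(X+q)J\ge2q\,l_-l_++s(1-t)\cdot\frac{vl_+^2}{\rho^2}\cdot2(l_--\rho).
\]
From $l_+\ge2\rho/(2+\rho)$ we get $vl_+^2/\rho^2\ge1-\rho^2/4$. Comparing power series gives
\[
2(l_--\rho)=I+(L-2\rho)\ge(1+\tfrac23\rho)I .
\]
Since $(1-\rho^2/4)(1+\frac23\rho)\ge1$ on $(0,1)$, \eqref{eq:logmean} and \eqref{eq:Wleft} give
\[
XJ>qI+s(1-t)I\ge W .
\]
This proves \eqref{eq:key}, and with it the lemma. \qed

\begin{thebibliography}{99}

\bibitem{CK}
P.~Chaudhary, K.~Khandelwal, The golden ratio and the spacings of multiples modulo $p$, arXiv:2611.40197 (2026).

\bibitem{Agol}
I.~Agol, Ideal triangulations of pseudo-Anosov mapping tori, in: Topology and Geometry in Dimension Three, Contemp. Math. 560, Amer. Math. Soc., 2011, pp.~1--17.

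\bibitem{Gueritaud}
F.~Gu\'eritaud, Veering triangulations and Cannon--Thurston maps, J. Topol. 9 (2016) 957--983.

\bibitem{dBE}
N.~G. de~Bruijn, P.~Erd\H{o}s, Sequences of points on a circle, Indag. Math. 11 (1949) 46--49.

\bibitem{Ramshaw}
L.~Ramshaw, On the gap structure of sequences of points on a circle, Indag. Math. 40 (1978) 527--541.

\bibitem{DJ}
A.~Dumitrescu, M.~Jiang, On the largest empty axis-parallel box amidst $n$ points, Algorithmica 66 (2013) 225--248.

\bibitem{BC}
B.~Bukh, T.-W. Chao, Empty axis-parallel boxes, Int. Math. Res. Not. IMRN (2022), arXiv:2009.05820.

\bibitem{KW}
R.~Kritzinger, J.~Wiart, Improved dispersion bounds for modified Fibonacci lattices, J. Complexity 63 (2021), arXiv:2007.02297.

\bibitem{LW}
T.~Lachmann, J.~Wiart, On the area of empty axis-parallel rectangles amidst 2-dimensional lattice points, arXiv:2109.11222 (2021).

\bibitem{CLRS}
B.~Chor, C.~E. Leiserson, R.~L. Rivest, J.~B. Shearer, An application of number theory to the organization of raster-graphics memory, J. ACM 33 (1986) 86--104.

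\bibitem{BD}
M.~Boshernitzan, V.~Delecroix, From a packing problem to quantitative recurrence in $[0,1]$ and the Lagrange spectrum of interval exchanges, Discrete Anal. (2017), arXiv:1608.04591.

\bibitem{AB}
P.~Alessandri, V.~Berth\'e, Three distance theorems and combinatorics on words, Enseign. Math. (2) 44 (1998) 103--132.

\end{thebibliography}
\end{document}
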